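# Chromatic numbers of spheres: the exact growth rate up to radius √3/2, and the bound χ(ℝⁿ) ≥ (1+√2−o(1))ⁿ

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $S_r^{n-1}\subset\mathbb R^n$ be the sphere of radius $r>1/2$. For $X\subset \mathbb R^n$, let $\chi(X)$ be the least number of colours needed to colour $X$ so that points at distance 1 receive different colours. Colourings are not assumed to be measurable.

### Previous results

Lovász [9] proved $\chi(S_r^{n-1})\ge n$. Raigorodskii [12] proved exponential growth for every fixed $r>1/2$. For $r<1/\sqrt2$ his base is $2q^q(1-q)^{1-q}$ with $q=1/(8r^2)$, which is less than $1.14$. These polynomial-method bounds were sharpened by Kostina [8] and in [14].

In the other direction, Rogers' covering theorem [13] gives
$$\chi(S_r^{n-1})=O\big(n^{5/2}(2r)^n\big)\tag{1}$$
uniformly in $r$ (see [12, §6]). For $r>\sqrt3/2$, Bikeev, Voronov and Raigorodskii [1], improving on Prosanov [11], lowered the base to $\frac{3\sqrt3}{2}(1-\frac1{4r^2})$, which is less than $2r$.

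For the whole space, the best bounds are those of Davies [3] (see also [4]):
$$(2+o(1))^n\le\chi(\mathbb R^n)\le(3\sqrt3/2+o(1))^n .$$
He also showed that the ordinary and measurable problems in $\mathbb R^n$ coincide for $n\ge4$. Ibiapina, Gomes, Pio, Belo and Ferreira [7] proved the double cap conjecture, which determines the growth rate for *measurable* colourings at $r=1/\sqrt2$. To my knowledge, the growth rate of $\chi(S_r^{n-1})$ itself was not known for any fixed $r>1/2$.

### New results

Put
$$\gamma(r)=\begin{cases}2r,& 1/2<r\le\sqrt3/2,\\[2pt] \sqrt{1-\frac1{2r^2}}+\sqrt{2-\frac1{2r^2}},& r\ge\sqrt3/2.\end{cases}$$

**Theorem 1.** *For every fixed $r>1/2$ we have $\chi(S_r^{n-1})\ge(\gamma(r)-o(1))^n$. Consequently*
$$\chi(S_r^{n-1})=(2r+o(1))^n\qquad\text{for }\ 1/2<r\le\sqrt3/2,$$
*and*
$$\chi(\mathbb R^n)\ge(1+\sqrt2-o(1))^n .$$

By [1], the formula $(2r+o(1))^n$ fails for every $r>\sqrt3/2$, so this range of radii is best possible. For larger radii a gap remains:

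| $r$ | $1/\sqrt2$ | $\sqrt3/2$ | $1$ | $2$ | $\mathbb R^n$ |
|---|---|---|---|---|---|
| new lower base | 1.414 | 1.732 | 1.932 | 2.305 | 2.414 |
| known upper base | 1.414 | 1.732 | 1.949 | 2.436 | 2.598 |

For small radii we also match (1) up to a polynomial factor, uniformly in $r$.

**Theorem 2.** *If $n\ge26$ and $1/2<r\le1/\sqrt2$, then $\chi(S_r^{n-1})\ge(2r)^n/100$.*

Thus, for large $n$, more than $n+1$ colours are needed already at $r=\frac12+\frac{\ln n+5}{2n}$. In [12] this was shown for $r\ge\frac12+cn^{-0.475}$.

Theorem 1 follows from a density bound and a transference theorem. Let $S$ be the unit sphere in $\mathbb R^n$, with uniform probability measure $\sigma$ and angular distance $d$. A set $A\subset S$ is *$t$-avoiding* if $x\cdot y\ne t$ for all $x,y\in A$. Let $m_n(t)$ be the supremum of $\sigma(A)$ over measurable $t$-avoiding sets. By inner regularity, compact sets suffice. Put
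$$\kappa(t)=\sqrt{2/(1-t)}\quad(-1<t\le\tfrac13),\qquad \kappa(t)=\sqrt t+\sqrt{1+t}\quad(\tfrac13\le t<1).$$
Then $\kappa$ is continuous and $\gamma(r)=\kappa(1-\frac1{2r^2})$.

**Theorem 3.** *For every $t\in(-1,1)$, $\ \limsup_n m_n(t)^{1/n}\le1/\kappa(t)$.*

**Theorem 4.** *Let $n\ge20$, and let $t$ be rational with $-1<t<1-\frac1{2r^2}$. Then $\chi(S_r^{n+5})\ge 1/(2m_n(t))$.*

### Method

Call two points of a $t$-avoiding set *near* if their inner product exceeds $t$. The main idea for Theorem 3 is that, in an avoiding set of measure $e^{-O(n)}$, the limiting probability of being near is a real-analytic function along any analytic family of couplings. If the set is too large, we construct a diffusion for which this probability vanishes at large times but not at small times.

The small-time estimate is the classical positivity argument of Blichfeldt and Rankin. The proof of analyticity follows Bernstein's argument that geometrically fast approximation implies analyticity.

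Theorem 4 is a spherical counterpart of Davies' Euclidean transference theorem [3], with a different proof. The use of the circle method at highly divisible distances follows Magyar [10] and Davies [2].

## 2. Analytic continuation of nearness

Fix $t=\cos\theta$ with $0<\theta<\pi$, and fix $C\ge1$. Let $n\to\infty$ along some sequence, and let $A=A_n\subset S$ be compact and $t$-avoiding. Call a probability measure $\mu$ *spread* if it is supported on $A$ and $\mu\le C^n\sigma$. Mixtures of spread measures are spread. "With high probability" means with probability tending to 1.

**Lemma 5.** *There is $\eta=\eta(C)>0$ such that, for large $n$, any independent $X,X'$ with spread laws satisfy $\mathbb P(|X\cdot X'-t|\le\eta)\le2^{-n}$.*

*Proof.* By the Funk–Hecke formula, for $\xi>0$ the operator on $L^2(\sigma)$ with kernel $e^{i\xi x\cdot y}$ acts on spherical harmonics of degree $\ell$ as multiplication by
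$$i^\ell\,\Gamma(n/2)\,(2/\xi)^{n/2-1}J_{\ell+n/2-1}(\xi).$$
These Bessel functions are bounded by 1. The densities of $X$ and $X'$ have $L^2$ norm at most $C^{n/2}$, and $\Gamma(n/2)\le(n/2)^{n/2-1}$. Hence, for $n\ge 4$,
$$|\mathbb E\,e^{i\xi X\cdot X'}|\le\min\{1,(C^4n/|\xi|)^{n/2-1}\}.$$

Put $j=\lfloor n/2\rfloor-3$, so that $j\ge n/3$ for large $n$. By Fourier inversion, $X\cdot X'$ has a density $U\in C^j(\mathbb R)$ with $\|U^{(j)}\|_\infty\le(C^4n)^{j+1}$. Since $A$ is compact, $U$ vanishes in a neighbourhood of $t$. For $|s-t|\le\eta$, Taylor's theorem gives
$$U(s)\le (C^4n)^{j+1}\eta^j/j!\le C^4n\,(3eC^4\eta)^j .$$
Take $\eta=1/(300C^4)$. ∎

**Lemma 6.** *Fix an open set $\mathcal D\subset\mathbb C$ and an open interval $J\subset\mathcal D\cap\mathbb R$. Suppose that for each $n$ we have:*

- *a probability space $(\Omega,\nu)$ and a measurable family $(\mu_\omega)_{\omega\in\Omega}$ of spread measures;*
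- *contractions $T_z$ of $L^2(\nu)$ depending holomorphically on $z\in\mathcal D$;*
- *for each $s\in J$, a random pair $(Y,Y')\in\Omega^2$ with $\mathbb E f(Y)g(Y')=\int f\,T_sg\,d\nu$ for bounded measurable $f,g$.*

*Given $(Y,Y')$, sample $X\sim\mu_Y$ and $X'\sim\mu_{Y'}$ independently, and put $p_n(s)=\mathbb P(X\cdot X'>t)$. If $p_n\to0$ pointwise on some nonempty open subinterval of $J$, then $p_n\to0$ pointwise on $J$.*

*Proof.* For $\mathbf i\in\{1,\dots,n\}^k$ let $f_{\mathbf i}(\omega)=\int x_{i_1}\cdots x_{i_k}\,d\mu_\omega(x)$. By Jensen's inequality, $\sum_{\mathbf i}f_{\mathbf i}^2\le1$. Therefore
$$\mathbb E(X\cdot X')^k=\sum_{\mathbf i}\int f_{\mathbf i}\,T_sf_{\mathbf i}\,d\nu$$
extends, as a function of $s$, to a holomorphic function on $\mathcal D$ bounded by 1.

Consider the polynomial
$$q_\ell(x)=\sum_{i:\ 2i-\ell>t\ell}\binom\ell i\Big(\frac{1+x}2\Big)^i\Big(\frac{1-x}2\Big)^{\ell-i}.$$
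It maps $[-1,1]$ into $[0,1]$, and the absolute values of its coefficients sum to at most $2^\ell$. Let $c=\eta^2/2$, with $\eta$ from Lemma 5. By Hoeffding's inequality, $|q_\ell(x)-\mathbf 1_{x>t}|\le e^{-c\ell}$ whenever $x\in[-1,1]$ and $|x-t|\ge\eta$.

Hence $\mathbb E\,q_\ell(X\cdot X')$ extends to a holomorphic function $F_{n,\ell}$ on $\mathcal D$. Applying Lemma 5 conditionally on $(Y,Y')$, we get
$$|F_{n,\ell}|\le2^\ell\ \text{ on }\mathcal D,\qquad |F_{n,\ell}-p_n|\le e^{-c\ell}+2^{-n}\ \text{ on }J .$$

By Montel's theorem, every subsequence has a further subsequence along which, for every $\ell$, $F_{n,\ell}$ converges to a holomorphic function $F_\ell$. Along it, $p_n$ converges pointwise on $J$ to a function $p$ with $|F_\ell-p|\le e^{-c\ell}$. It suffices to show $p\equiv0$.

The difference $F_{\ell+1}-F_\ell$ is bounded by $3\cdot2^\ell$ on $\mathcal D$ and by $2e^{-c\ell}$ on $J$. Given $s\in J$, apply the two-constants theorem in the upper and lower halves of a small disc centred at $s$. The harmonic measure of the diameter tends to 1 as we approach $s$. So
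$$|F_{\ell+1}-F_\ell|\le3e^{-c\ell/2}$$
on a complex neighbourhood of $s$ that does not depend on $\ell$. Thus $p=\lim F_\ell$ is real-analytic on $J$. It vanishes on an interval, so $p\equiv0$. ∎

**Lemma 7.** *Fix $c>\sin(\theta/2)$. For each $n$ let $(G,X)$ be a random pair such that $G\sim N(0,I_n/n)$ and the conditional law of $X$ given $G$ is spread. Suppose $X\cdot G\ge c$ with high probability. If $X'$ is an independent copy of $X$, then $\mathbb P(X\cdot X'>t)\to0$.*

*Proof.* Let $\mu_g$ be the law of $X$ given $G=g$. For $s\in(-1,1)$, let $(G,G')$ be a Gaussian pair with correlation $s$. The associated Mehler operator multiplies Hermite polynomials of degree $\ell$ by $s^\ell$, so it extends to a holomorphic family of contractions on the unit disc.

Sample $X\sim\mu_G$ and $X'\sim\mu_{G'}$ as in Lemma 6. With high probability, $|G|=1+o(1)$ and
$$(X-X')\cdot G=X\cdot G+X'\cdot G'-X'\cdot(G+G')\ge2c-\sqrt{2+2s}-o(1).$$
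For all $s$ close enough to $-1$, this forces $|X-X'|>2\sin(\theta/2)$, that is, $X\cdot X'<t$. So $p_n(s)\to0$ for these $s$. Lemma 6 gives $p_n(0)\to0$, which is the claim. ∎

## 3. Proof of Theorem 3

Write $t=\cos\theta$. Put $R=\pi/2-\theta/2$ if $t\le1/3$, and $R=\arccos\sqrt t$ if $t>1/3$. Let $\psi=\theta/2+R$. Since $\sin^2(\theta/2)=(1-t)/2$, in both cases
$$\psi\le\frac\pi2,\qquad\cos^2R\ge t,\qquad\kappa(t)=\frac{\sin\psi}{\sin(\theta/2)}.\tag{2}$$

Suppose the theorem fails. Then there are $\alpha\in(1/\kappa(t),1)$ and, for infinitely many $n$, compact $t$-avoiding sets $A$ with $\sigma(A)\ge2\alpha^n$. Fix $\varepsilon>0$ so small that
$$a:=\theta/2+4\varepsilon<\pi/2,\qquad\sin a<\alpha\sin\psi .$$

### Step 1. Spread measures

Let $B(x,\varepsilon)$ be the cap of angular radius $\varepsilon$ about $x$. The function $x\mapsto\sigma(A\cap B(x,\varepsilon))/\sigma(B(x,\varepsilon))$ is continuous, takes values in $[0,1]$, and has mean $\sigma(A)$. So the compact set $E$ on which it is at least $\alpha^n$ satisfies $\sigma(E)\ge\alpha^n$.

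For $y\in S$, let $x(y)$ be the lexicographically first nearest point of $E$. Let $\mu_y$ be the uniform probability measure on $A\cap B(x(y),\varepsilon)$. These measures are spread, for some $C=C(\alpha,\varepsilon)$, and
$$d(X,y)\le d(y,E)+\varepsilon\qquad\text{for }X\sim\mu_y.\tag{3}$$

### Step 2. A Gibbs measure near $E$

For $u\in[0,\pi]$ put
$$V(u)=\sigma\{y:d(y,E)\le u\},\qquad w(u)=\log\sin\min(a+u,\pi/2).$$
The function $V$ is upper semicontinuous and $w$ is concave. Let $\rho_n$ maximise $V(u)e^{-nw(u)}$, and call the maximum $M_n$. Comparison with $u=0$ gives
$$e^{w(\rho_n)}\le(\sin a)/\alpha<\sin\psi.$$
Pass to a subsequence with $\rho_n\to\rho$. Then $a+\rho<\psi$, that is,
$$\rho+4\varepsilon<R.\tag{4}$$
Put $b=\sin(a+\rho)$ and $\beta=\cot(a+\rho)=w'(\rho)>0$. Note that $1+\beta^2=b^{-2}$.

By averaging $d(\cdot,E)$ over small rotations, choose a smooth function $h$ on $S$ with $|\nabla h|\le1$ and $|h-d(\cdot,E)|\le1/n$. Let $\nu$ be the probability measure proportional to $e^{-n\beta h}\sigma$. We claim that
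$$\delta_n:=\nu\{y:d(y,E)>\rho+\varepsilon\}\to0.\tag{5}$$

The total mass of $e^{-n\beta h}\sigma$ is at least
$$e^{-\beta}V(\rho_n)e^{-n\beta\rho_n}=M_n\,e^{n(w(\rho)-\beta\rho)+o(n)} .$$
Split the set in (5) into $O(n)$ shells of width at most $1/n$, according to the value of $d(y,E)$. Since $V(u)\le M_ne^{nw(u)}$, its mass is at most
$$O(n)\,M_n\exp\Big(n\max_{u\ge\rho+\varepsilon}\big(w(u)-\beta u\big)\Big).$$
The concave function $w(u)-\beta u$ has zero derivative at $\rho$ and is strictly concave near $\rho$. So this maximum is strictly less than $w(\rho)-\beta\rho$, and (5) follows.

### Step 3. The diffusion

Let $(Y_s)$ be the diffusion on $S$ with generator $\mathcal L=\frac1n\Delta_S-\beta\nabla h\cdot\nabla$. In terms of a standard Brownian motion $W$ in $\mathbb R^n$, it solves the Itô equation
$$dY=\sqrt{2/n}\,(I-YY^{T})\,dW-\Big(\frac{n-1}nY+\beta\nabla h(Y)\Big)ds.\tag{6}$$
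The operator $\mathcal L$ is self-adjoint and nonpositive on $L^2(\nu)$. So $\nu$ is stationary, and $T_z=e^{2z\mathcal L}$ is a holomorphic family of contractions on $\operatorname{Re}z>0$.

Take $Y_0\sim\nu$ and run two conditionally independent copies $Y_s,Y'_s$ of the diffusion from $Y_0$. Then
$$\mathbb E f(Y_s)g(Y_s')=\int (e^{s\mathcal L}f)(e^{s\mathcal L}g)\,d\nu=\int f\,T_sg\,d\nu.$$
Sample $X\sim\mu_{Y_s}$ and $X'\sim\mu_{Y'_s}$ independently, and put $p_n(s)=\mathbb P(X\cdot X'>t)$. This is the setting of Lemma 6, with $J=(0,\infty)$.

### Step 4. For every sufficiently large $s$, $p_n(s)\to0$

Start (6) at an arbitrary point $y$. Using the same Brownian motion, define a stationary Ornstein–Uhlenbeck process by
$$dZ=\sqrt{2/n}\,dW-b^{-2}Z\,ds,\qquad Z_0\sim N(0,b^2I_n/n)\text{ independent of }W .$$
Let $m_s=Y_s\cdot Z_s$. Itô's formula gives
$$dm=\Big(2-(Y+\beta\nabla h)\cdot Z-b^{-2}m+\frac{m-2}n\Big)ds+\sqrt{2/n}\,\big((I-YY^T)Z+Y\big)\cdot dW .$$
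Since $\nabla h(Y)\perp Y$, we have $|Y+\beta\nabla h|\le\sqrt{1+\beta^2}=1/b$. So the drift is at least $1-b^{-2}m_s-\zeta_s$, where
$$\zeta_s=\big||Z_s|/b-1\big|+(2+|Z_s|)/n,\qquad\mathbb E\zeta_s=O(n^{-1/2}).$$

Multiply by $e^{s/b^2}$ and integrate. For fixed $s$, both $m_0$ and the stochastic integral are $O(n^{-1/2})$ in $L^2$. Hence $G=Z_s/b$, which has law $N(0,I_n/n)$, satisfies
$$Y_s\cdot G\ge b\,(1-e^{-s/b^2})-o(1)$$
with high probability, uniformly in $y$.

Fix any $s$ so large that $b(1-e^{-s/b^2})>\sin(a+\rho-\varepsilon)$. Then, with high probability,
$$d(Y_s,G/|G|)\le\pi/2-a-\rho+\varepsilon.\tag{7}$$

Call $y$ *good* if $\mathbb P(d(Y_s,E)>\rho+\varepsilon\mid Y_0=y)\le\sqrt{\delta_n}$. By stationarity and Markov's inequality, the good points have $\nu$-measure at least $1-\sqrt{\delta_n}$.

Take any sequence of good starting points $y_n$, and sample $X\sim\mu_{Y_s}$. By (3) and (7), with high probability
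$$d(X,G/|G|)\le\pi/2-a+3\varepsilon=\pi/2-\theta/2-\varepsilon .$$
Thus $X\cdot G\ge\sin(\theta/2+\varepsilon/2)$ with high probability. The law of $X$ given $G$ is a mixture of spread measures, hence spread. Since $X$ and $X'$ are independent and identically distributed given $Y_0$, Lemma 7 yields
$$\mathbb P(X\cdot X'>t\mid Y_0=y_n)\to0.$$
The sequence $y_n$ was arbitrary, so the convergence is uniform over good points. Therefore $p_n(s)\to0$.

### Step 5. Contradiction at small times

By Step 4 and Lemma 6, $p_n(s)\to0$ for *every* $s>0$. Hence
$$\limsup_n\mathbb E\,X\cdot X'\le t\qquad\text{for every }s>0.\tag{8}$$
On the other hand, conditional independence and Cauchy–Schwarz give
$$\mathbb E\,X\cdot X'=\mathbb E\,\big|\mathbb E[X\mid Y_0]\big|^2\ge(\mathbb E\,X\cdot Y_0)^2 .$$
The drift in (6) has norm at most $1+\beta$, so
$$\mathbb E|Y_s-Y_0|^2=2-2\,\mathbb E\,Y_s\cdot Y_0\le2(1+\beta)s.$$
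Together with (3) and (5), this gives
$$\mathbb E\,X\cdot Y_0\ge\cos(\rho+2\varepsilon)-\sqrt{2(1+\beta)s}-o(1).$$
By (4), $\cos(\rho+2\varepsilon)>\cos R>0$. For small $s>0$ we conclude, using (2), that $\liminf_n\mathbb E\,X\cdot X'>\cos^2R\ge t$. This contradicts (8). ∎

## 4. Proof of Theorem 4

The notation in this section is independent of Section 3. Put $k=n-1\ge19$, $D=2-2t$ and $e(x)=e^{2\pi ix}$. Then $D$ is rational and $D^{-1/2}<r$. Let $\mathbb B$ be the closed unit ball in $\mathbb R^k$, and define
$$\iota(\xi)=(\xi,\sqrt{1-|\xi|^2})\in S,\qquad\Delta(\xi,\xi')=|\iota(\xi)-\iota(\xi')|^2 .$$
Fix a proper colouring of $S_r^{n+5}$ with $\chi$ colours. Implied constants depend only on $k$.

### Step 1. Lifting all lattice points of a ball to one sphere

Let $L=j!$ and $R=L^4$, where $j\to\infty$. For $u\in\mathbb Z^k\cap R\mathbb B$, put $M=R^2+L^6-|u|^2$. Let $y_0\in[0,L^2)$ be the residue of $M$ modulo $L^2$. Then
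$$M'=(M-y_0-L^2y_0^2)/L^2$$
is a nonnegative integer. Put $y_1=\lfloor\sqrt{M'}\rfloor$. By Lagrange's theorem, write $M'-y_1^2=y_2^2+\dots+y_5^2$ with integers $y_i$; this sum is at most $2\sqrt{M'}$. Define
$$\Phi(u)=\Big(u,\ Ly_1,\ Ly_0+\frac1{2L},\ Ly_2,\dots,Ly_5\Big)\in\mathbb R^{n+5}.$$

Then $|\Phi(u)|^2=R^2+L^6+1/(4L^2)$ for every $u$, and $\Phi(u)/R=(\iota(u/R),0)+o(1)$ uniformly in $u$. Write $y(u)=(y_0,\dots,y_5)$ and $Q(u,v)=|\Phi(u)-\Phi(v)|^2$. We have
$$Q(u,v)=|u-v|^2+L^2|y(u)-y(v)|^2,\qquad \frac{Q(u,v)}{R^2}=\Delta\Big(\frac uR,\frac vR\Big)+o(1).\tag{9}$$

For large $j$, the points $\Phi(u)/(R\sqrt D)$ lie on a sphere of radius less than $r$. Appending a constant coordinate places them on $S_r^{n+5}$. This gives a colouring of $\mathbb Z^k\cap R\mathbb B$ in which no monochromatic pair has $Q(u,v)=DR^2$.

Let $\widehat{\mathbb Z}=\varprojlim\mathbb Z/q\mathbb Z$, with its Haar probability measure. The measures $R^{-k}\sum_u\delta_{(u/R,\,u)}$ on the compact space $\mathbb B\times\widehat{\mathbb Z}^k$ converge weakly to $d\xi\,dx$. Pass to a subsequence of $j$ along which the part belonging to each colour also converges. These limits have densities with values in $[0,1]$, and the densities sum to 1 almost everywhere.

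Fix one colour. Let $I_j$ be its class and $F(\xi,x)$ its limiting density.

### Step 2. An exponential sum

Fix $W\in\mathbb N$ and $a\in\widehat{\mathbb Z}^k$. Put $P=R/W$ and
$$\Sigma_j(\alpha)=P^{-2k}\sum_{\substack{u,v\in I_j\\u\equiv v\equiv a\ (\mathrm{mod}\ W)}}e\Big(\alpha\,\frac{Q(u,v)-DR^2}{W^2}\Big).$$
For large $j$, every fraction here is a nonzero integer. Therefore $\int_0^1\Sigma_j(\alpha)\,d\alpha=0$.

**Claim.** *Let $\alpha=b/q+\beta/P^2$ with $\gcd(b,q)=1$, $q\le P$ and $|\beta|\le P/q$. Put $H=q(1+|\beta|)$. Then*
$$\Sigma_j(\alpha)=O(H^{-3}),\quad\text{uniformly in }W\text{ and }a.\tag{10}$$

*Proof.* First we count the integers $|h|\le8P$ with $\|\alpha h\|\le1/P$, where $\|\cdot\|$ is the distance to $\mathbb Z$. Since $|\beta h/P^2|\le8/q$, such $h$ satisfy $\|bh/q\|\le9/q$, so they lie in $O(1)$ residue classes modulo $q$. Within one class, $\beta h/P^2$ is prescribed modulo 1 up to an error $1/P$. This confines $h$ to $O(1)$ intervals of length $O(P/(1+|\beta|))$. As $H\le2P$, the count is $O(1+P/H)=O(P/H)$.

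Consequently the points $2\alpha w$, for integers $|w|\le2P$, split into $O(P/H)$ families that are $1/P$-separated modulo 1. The large sieve inequality [6, Ch. 7] states that, for $\delta$-separated points $\vartheta_i$ and a function $g$ supported on $N$ consecutive integers,
$$\sum_i\Big|\sum_{w'}g(w')e(\vartheta_iw')\Big|^2\le(N+\delta^{-1})\sum_{w'}|g(w')|^2 .$$
So the matrix $(e(-2\alpha ww'))_{|w|,|w'|\le2P}$ has operator norm $O(PH^{-1/2})$. Taking its $k$-th tensor power, we obtain
$$\sum_{w,w'\in\mathbb Z^k\cap[-2P,2P]^k}f(w)g(w')\,e(-2\alpha\,w\cdot w')=O(P^{2k}H^{-k/2})\quad\text{if }|f|,|g|\le1.\tag{11}$$

Let $a_0\in\{0,\dots,W-1\}^k$ be the residue of $a$ modulo $W$. Write $u=a_0+Ww$ and $v=a_0+Ww'$. Put $z=(L/W)y(u)$ and $z'=(L/W)y(v)$. These vectors lie in $\mathbb Z^6\cap[-2P,2P]^6$, and
$$Q(u,v)/W^2=|w-w'|^2+|z-z'|^2.$$
Thus $P^{2k}\Sigma_j(\alpha)$ is a sum as in (11), with the extra factor $e(-2\alpha\,z\cdot z')$.

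To remove this factor, split the values of $u$ into $O(H^6)$ groups, according to $z$ modulo $q$ and to the cube of side $P/(1+|\beta|)$ containing $z$. If $z^*$ is one value of $z$ in a group, then throughout that group
$$e(-2\alpha\,z\cdot z')=e(-2\alpha\,z^*\cdot z')\prod_{i=1}^6e\Big(-4\cdot\frac{\beta(z_i-z_i^*)}P\cdot\frac{z_i'}{2P}\Big).$$
The first factor depends only on $v$, and both fractions have absolute value at most 1. Expanding in power series writes the right side as a combination of products $f(w)g(w')$ with $|f|,|g|\le1$, whose coefficients have absolute sum $O(1)$. By (11), $\Sigma_j(\alpha)=O(H^{6-k/2})=O(H^{-3})$. ∎

### Step 3. Two limits

Use the Farey dissection of $\mathbb R/\mathbb Z$ of order $P$. In the variable $\beta$, the arc around $b/q$ contains $\{|\beta|\le P/(2q)\}$ and is contained in $\{|\beta|\le P/q\}$.

Fix $b/q$ and $\beta$. For large $j$, $qW^2$ divides both $L^2$ and $DR^2$. By (9) and weak convergence, $\Sigma_j(b/q+\beta/P^2)$ tends to
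$$\Sigma_{W,a}(b/q,\beta)=\int F(\xi,a+Wx)\,F(\xi',a+Wx')\;e\Big(\frac bq|x-x'|^2+\beta\big(\Delta(\xi,\xi')-D\big)\Big)\,d\xi\,dx\,d\xi'dx' .$$
The bound $H^{-3}$ is integrable over $(b/q,\beta)\in\mathbb Q/\mathbb Z\times\mathbb R$. Applying dominated convergence to $P^2\int_0^1\Sigma_j=0$ gives
$$\sum_{b/q\in\mathbb Q/\mathbb Z}\ \int_{\mathbb R}\Sigma_{W,a}(b/q,\beta)\,d\beta=0,\qquad\Sigma_{W,a}(b/q,\beta)=O(H^{-3}).\tag{12}$$

Now let $W\to\infty$ through factorials, so that $Wx\to0$ uniformly on $\widehat{\mathbb Z}^k$. By continuity of translations in $L^1$,
$$\int|F(\xi,a+Wx)-F(\xi,a)|\,d\xi\,dx\,da\to0 .$$
Along a subsequence, the integral over $(\xi,x)$ tends to 0 for almost every $a$. Fix such an $a$ and put $f=F(\cdot,a)$. Then $\Sigma_{W,a}(b/q,\beta)\to\mathcal G(b/q)^k\mathcal J(\beta)$, where
$$\mathcal G(b/q)=\frac1q\sum_{x\bmod q}e(bx^2/q),\qquad\mathcal J(\beta)=\iint f(\xi)f(\xi')\,e\big(\beta(\Delta(\xi,\xi')-D)\big)\,d\xi\,d\xi' .$$
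The case $q=1$ of the bound in (12) shows that $\mathcal J$ is integrable. Dominated convergence in (12) gives
$$\Big(\sum_{b/q}\mathcal G(b/q)^k\Big)\int_{\mathbb R}\mathcal J(\beta)\,d\beta=0 .$$

The Gauss sums satisfy $\mathcal G(0)=1$, $\mathcal G(1/2)=0$ and $|\mathcal G(b/q)|\le\sqrt{2/q}$. So the first factor differs from 1 by at most $\sum_{q\ge3}q(2/q)^9<1$, and therefore $\int\mathcal J=0$. By Fourier inversion, the image of $f(\xi)f(\xi')\,d\xi\,d\xi'$ under $\Delta$ has a continuous density that vanishes at $D$.

### Step 4. A measurable avoiding set

This step is a density-point argument of the kind used by DeCorte and Pikhurko [5]. Write the image of $f\,d\xi$ under $\iota$ as $\tilde f\,d\sigma$. The function $\tilde f$ is bounded and nonnegative: on the upper hemisphere it is a constant multiple of $x_nf(x_1,\dots,x_{n-1})$. Define
$$K(x\cdot y)=\int_{SO(n)}\tilde f(gx)\tilde f(gy)\,dg .$$
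The function $K$ is continuous, by continuity of translations in $L^2(SO(n))$. The image of $\tilde f\sigma\otimes\tilde f\sigma$ under the inner product has density proportional to $(1-s^2)^{(n-3)/2}K(s)$. So Step 3 gives $K(t)=0$.

Choose a nonnegative approximate identity $(\varphi_i)$ on $SO(n)$. After passing to a subsequence,
$$\int\varphi_i(g)\,|\tilde f(gx)-\tilde f(x)|\,dg\to0$$
for all $x$ outside a null set $N$. If $x,y\notin N$ and $x\cdot y=t$, then $K(t)=0$ gives
$$\tilde f(x)\tilde f(y)=\lim_i\int\varphi_i(g)\tilde f(gx)\tilde f(gy)\,dg=0 .$$
Thus $\{\tilde f>0\}\setminus N$ is $t$-avoiding, and $\sigma\{\tilde f>0\}\le m_n(t)$.

For almost every $a$, this conclusion holds for all colours at once, and the functions $F(\cdot,a)$ of the different colours sum to 1 almost everywhere. The $\chi$ sets $\{\tilde f>0\}$ then cover the upper hemisphere up to a null set. Hence $\chi\,m_n(t)\ge1/2$. ∎

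## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** For each rational $t\in(-1,1-\frac1{2r^2})$, Theorems 3 and 4 give
$$\liminf_n\chi(S_r^{n-1})^{1/n}\ge\kappa(t).$$
Letting $t\uparrow1-\frac1{2r^2}$ gives the base $\gamma(r)$. For $r\le\sqrt3/2$, the matching upper bound is (1). Finally, $\chi(\mathbb R^n)\ge\chi(S_r^{n-1})$ for every $r$, and $\gamma(r)\to1+\sqrt2$ as $r\to\infty$. ∎

For Theorem 2 we need a non-asymptotic density bound. At $t=0$ a sharper bound is given by the double cap theorem [7].

**Lemma 8.** *If $n=2k+2\ge4$ and $-1<t\le0$, then $m_n(t)\le2\big(\frac{1-t}2\big)^k$.*

*Proof.* Let $A$ be compact and $t$-avoiding, and put $K(x\cdot y)=\int_{SO(n)}\mathbf 1_A(gx)\mathbf 1_A(gy)\,dg$. Expanding $\mathbf 1_A$ in spherical harmonics gives $K=\sum_{\ell\ge0}c_\ell P_\ell$. Here the $P_\ell$ are the Gegenbauer polynomials with $P_\ell(1)=1$, and
$$c_\ell\ge0,\qquad c_0=\sigma(A)^2,\qquad\sum_\ell c_\ell=\sigma(A).$$

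Let $T_\ell$ denote the Chebyshev polynomials and $(x)_\ell$ the rising factorial. Rodrigues' formula reads
$$(1-s^2)^{k-1/2}P_\ell(s)=\frac{1}{2^\ell(k+\frac12)_\ell}\Big(-\frac d{ds}\Big)^\ell(1-s^2)^{\ell+k-1/2},$$
and with $k=0$ it holds for $T_\ell$. Comparing the two formulas gives
$$\Big(-\frac d{ds}\Big)^k\Big[(1-s^2)^{k-1/2}P_\ell(s)\Big]=2^k(\tfrac12)_k\,\frac{T_{\ell+k}(s)}{\sqrt{1-s^2}},$$
with a constant that does not depend on $\ell$. The derivatives of the bracket of order less than $k$ vanish at $\pm1$.

Let $U(s)=(1-s^2)^{k-1/2}K(s)$, extended by zero outside $[-1,1]$. Its $k$-th distributional derivative is therefore a nonzero constant times $H(s)/\sqrt{1-s^2}$ on $(-1,1)$, and zero elsewhere, where
$$H=\sum_\ell c_\ell T_{\ell+k},\qquad|H|\le\sigma(A).$$
The function $U$ vanishes near $t$, so we can integrate by parts separately on $[-1,t]$ and $[t,1]$. On each of these intervals, $H(s)/\sqrt{1-s^2}$ is thus orthogonal to all polynomials of degree less than $k$.

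On each interval we may therefore replace $T_k$, in the integral below, by any polynomial of degree $k$ with the same leading coefficient. Both intervals have length at most $1-t$, so a rescaled Chebyshev polynomial provides a replacement bounded by $(\frac{1-t}2)^k$. Hence
$$\frac\pi2\,\sigma(A)^2=\int_{-1}^1\frac{H(s)T_k(s)}{\sqrt{1-s^2}}\,ds\le\pi\,\sigma(A)\Big(\frac{1-t}2\Big)^k.\qquad∎$$

**Proof of Theorem 2.** Let $n'$ be the even number in $\{n-7,n-6\}$. Then $n'\ge20$ and $S_r^{n'+5}\subset S_r^{n-1}$. Apply Theorem 4 and Lemma 8 in dimension $n'$, with rational $t\uparrow1-\frac1{2r^2}\le0$. Since $2r\le\sqrt2$, we obtain
$$\chi(S_r^{n-1})\ge\tfrac14(2r)^{n'-2}\ge\tfrac14(2r)^{n-9}\ge(2r)^n/100.\qquad∎$$
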